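\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\F{\mathcal{F}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\HH{\mathcal{H}}
\def\one{\mathbf{1}}
\def\ee{\mathbf{e}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title[The loss in exceptional set estimates]{Exceptional set estimates for orthogonal projections with quasi-polylogarithmic loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Ren and Wang, an $a$-dimensional planar set has a projection of dimension at least $(a+t)/2$ in almost every direction of a $t$-dimensional family, provided that $0<t<a<2-t$. At a single scale $\delta$, their estimate loses a factor $\delta^{-\epsilon}$. In this paper we show that the loss is at most
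\[
\exp\big((\log\log(1/\delta))^{C}\big)
\]
for an absolute constant $C$. As a consequence, Oberlin's exceptional set estimate holds at the level of Hausdorff measures, up to a factor of this size in the gauge. The proof is self-contained and uses no sum-product theorem. It combines a fractal uncertainty principle with a robust form of Mann's theorem, applied to sets of scales.
\end{abstract}

\maketitle

\section{Introduction}

For $e\in\mathcal S^1$, write $\pi_e$ for the orthogonal projection of the plane onto the span of $e$. Marstrand \cite{Marstrand} showed that an analytic set $A\subseteq\R^2$ of Hausdorff dimension $a$ satisfies $\dim_H(\pi_eA)=\min\{a,1\}$ in almost every direction. For $s\le\min\{a,1\}$, the directions in which the dimension drops below $s$ form the exceptional set
\[
E_s(A)=\{e\in\mathcal S^1\mid \dim_H(\pi_eA)<s\}.
\]
Its dimension is at most $s$ by a theorem of Kaufman \cite{Kaufman}, and at most $\max\{1+s-a,0\}$ by a theorem of Falconer \cite{Falconer}. Bourgain \cite{Bourgain} showed that it tends to $0$ as $s$ decreases to $a/2$. The optimal bound was predicted by Oberlin \cite{Oberlin} and established by Ren and Wang, who built on work of Orponen and Shmerkin \cite{OSabc}.

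\begin{theorem}[\cite{RenWang}]\label{thm:RW}
If $A\subseteq\R^2$ is analytic, $\dim_H(A)=a$ and $0<s\le\min\{a,1\}$, then $\dim_H(E_s(A))\le\max\{2s-a,0\}$.
\end{theorem}

This planar theorem also underlies sharp results in higher dimensions. Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{CCLLMS} deduced from it the optimal bounds for projections of $\R^n$ onto lines and hyperplanes, and Cs\"ornyei and Stull \cite{CS} have since discretized that induction.

In this paper we ask how accurate the planar estimate is at a given scale $\delta$. For finite sets and exact projections, the Szemer\'edi--Trotter theorem \cite{ST} gives the corresponding bound up to a constant. At the two ends of the range, $s=a$ and $s=1$, the energy methods of Kaufman and Falconer lose only logarithms. In between, the discretized theorem of Ren and Wang loses $\delta^{-\epsilon}$. Its proof passes through Bourgain's theorem and several layers of bootstrapping. Later refinements \cite{OSmild,OSspread,CSWZ} have losses of the same kind, and we know of no published explicit rate.

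Our main result reduces the loss to a quasi-polynomial in $\log(1/\delta)$. Logarithms are in base $2$, and we parametrize projections by $\pi_\theta(x,b)=\theta x+b$ for $\theta\in[0,1)$.

\begin{definition}
Let $K\ge1$. A probability measure $\mu$ is a \emph{$(\delta,a,K)$-measure} if $\mu(B(z,r))\le Kr^a$ for all $z$ and all $r\ge\delta$. A finite set is a \emph{$(\delta,a,K)$-set} if its uniform measure is a $(\delta,a,K)$-measure.
\end{definition}

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $0<t<a<2-t$ and $s=(a+t)/2$, and let $\delta$ be sufficiently small, locally uniformly in $(a,t)$. If $\mu$ is a $(\delta,a,K)$-measure on $[0,1)^2$ and $\lambda$ is a $(\delta,t,K)$-measure on $[0,1)$, then
\[
\pi_\theta\mu\big(B(\pi_\theta z,\delta)\big)\le (2K)^{(\log\log(1/\delta))^{C_0}}\,\delta^{s}
\]
for all $(\theta,z)$ outside a set of $\lambda\times\mu$ measure at most $(\log(1/\delta))^{-100}$.
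\end{theorem}

We record two consequences. Let $|\cdot|_\delta$ denote the $\delta$-covering number, and let
\[
\Lambda(r)=2^{(\log\log(1/r))^{C_0+1}}.
\]

\begin{corollary}\label{cor:sets}
Let $0<t<a<2-t$, and let $\delta$ be small in terms of $a,t,K$. Let $P\subseteq[0,1)^2$ be a $(\delta,a,K)$-set and $\Theta\subseteq[0,1)$ a $(\delta,t,K)$-set. Then for at least $99\%$ of the $\theta\in\Theta$,
\[
|\pi_\theta P'|_\delta\ge \Lambda(\delta)^{-1}\delta^{-(a+t)/2}\qquad\text{for all $P'\subseteq P$ with $|P'|\ge|P|/100$}.
\]
\end{corollary}

\begin{corollary}\label{cor:gauge}
Let $A\subseteq\R^2$ be analytic with $\HH^a(A)>0$, and let $a/2<s<\min\{a,1\}$.
\begin{enumerate}[(a)]
\item For $\HH^{2s-a}$-almost every $e$, the set $\pi_eA$ has infinite Hausdorff measure for the gauge $r^s\Lambda(r)$.
\item The set $\{e\mid\HH^s(\pi_eA)<\infty\}$ has zero Hausdorff measure for the gauge $r^{2s-a}/\Lambda(r)$.
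\end{enumerate}
\end{corollary}

Corollary \ref{cor:gauge} implies Theorem \ref{thm:RW}, which is not used in our proofs.

\begin{remark}\label{rmk:lattice}
Corollary \ref{cor:sets} is sharp apart from the factor $\Lambda(\delta)$, by the usual lattice example. Take integers $N_0\approx\delta^{-t}$ and $N_1\approx\delta^{-(s-t)}$. Let $\Theta=N_0^{-1}\Z\cap[0,1)$ and $P=(N_1^{-1}\Z\times(N_0N_1)^{-1}\Z)\cap[0,1)^2$. The hypotheses hold with bounded $K$, and $|\pi_\theta P|\le2N_0N_1\approx\delta^{-s}$ for every $\theta\in\Theta$.
\end{remark}

\begin{remark}
The proof gives a better dependence on large $K$; see \eqref{eq:final}. For instance, if $K=\delta^{-\epsilon}$ then the loss is $\delta^{-O(\epsilon\log(1/\epsilon))}$. We do not determine the true order of the loss, and in particular we do not obtain a power of $\log(1/\delta)$. The argument also uses the independence of $\theta$ and $z$, so it does not cover general Furstenberg configurations.
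\end{remark}

\begin{remark}
The proof attaches three sets of scales in $[0,n)$, where $\delta=2^{-n}$, to a random pair $(\theta,z)$. The set $U$ records where $\lambda$ branches near $\theta$, the set $V$ records where the fiber through $z$ branches, and the set $W$ records where $\pi_\theta\mu$ may fail to be smooth. In Remark \ref{rmk:lattice} they are roughly $[0,tn)$, $[0,(s-t)n)$ and $[sn,n)$. We show that $u+v=w$ has few solutions in these sets, and that this forces their densities to add up to at most $1$. We never pass to uniform subsets, since that step alone would cost more than the stated loss.

Several ingredients have well-known ancestors. The principle that branching in one set forces saturation in another is central to the work of Bourgain \cite{Bourgain} and Hochman \cite{Hochman}. Orponen and Shmerkin \cite{OSspread}, and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}, treat direction sets that branch at most scales. The cancellation in Lemma \ref{lem:fup} is Dolgopyat's \cite{Dolgopyat}, in the form that Dyatlov and Jin \cite{DJ} used for the fractal uncertainty principle. Lemma \ref{lem:sumset} is modeled on the density theorems of Besicovitch \cite{Besicovitch} and Mann \cite{Mann42,Mann51}.
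\end{remark}

\section{Proof of the sumset bound}

In this section all intervals consist of integers, and a \emph{block} of a set is a maximal interval contained in it. Mann's theorem concerns sets in which $u+v=w$ has no solutions. We need to allow each element to occur in a few solutions, and still keep the error polylogarithmic. The idea is to count separately on each stretch where a run of $V$ is followed by a run of $W$, and then to average the errors over many translates of $U$.

\begin{lemma}\label{lem:sumset}
Let $t,g,1-t-g\ge\gamma>0$, let $c\ge0$ and $m\ge2$, and let $\varrho$ be an integer that is large in terms of $\gamma$. Let $U,V,W\subseteq[0,m)$, and let $E\subseteq W$ contain the endpoints of all blocks of $W$. Put $V^+=V+\{0,1,2\}$, and call $(u,v,w)\in U\times V^+\times W$ a \emph{triple} if $u+v=w$. Suppose that
\begin{enumerate}[(i)]
\item $|U\cap[0,u)|\ge tu-c$ for $0\le u\le m$;
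\item $|W\cap[w,m)|\ge g(m-w)+|E\cap[w,m)|/\varrho-c$ for $0\le w\le m$;
\item each $w\in W$ lies in at most $\varrho$ triples, and each $v\in V^+$ lies in at most $\varrho$ triples with $w\notin E$.
\end{enumerate}
Then, with $\Delta=c+\varrho^8\log m$ and $C=C(\gamma)$,
\[
|V|\le(1-t-g)m+C\Delta\log(2+m/\Delta).
\]
\end{lemma}

\begin{proof}
Let $V\ne\emptyset$, $v_0=\min V$ and $N=m-v_0$. It is enough to find $0\le u\le N/2$ with
\begin{equation}\label{eq:step}
|V\cap[v_0,m-u)|\le(1-t-g)(N-u)+C\Delta .
\end{equation}
Indeed, the hypotheses pass to subsets of $V$. So we can repeat the argument with $V\cap[m-u,m)$, until the remaining interval is shorter than $\Delta$.

\medskip\noindent\textbf{Step 1: The translates.}
Let $P=3\varrho^3$, $M=\varrho^8\lceil\log(2m+1)\rceil$ and $t'=t-2(c+M+P+1)/N$. If $t'<t/2$, then $N\le C\Delta$ and we take $u=0$. Otherwise put $f(u)=|U\cap[0,u)|-t'u$. By (i), $f(u)>M+P$ for $N/2\le u\le N$. For $0\le i\le M+P$, let $u_i$ be the largest $u\le N$ with $f(u)\le i$. Then $u_i<N/2$, $u_i\in U$ and $i-1<f(u_i)\le i$, so the $u_i$ are strictly increasing. For $i\le M$ and $u_i<u\le N$,
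\begin{equation}\label{eq:surplus}
f(u)-f(u_i)>0,\qquad\text{and}\qquad f(u)-f(u_i)>P\quad\text{if }u>u_{i+P}.
\end{equation}

Let $K_i$ be the number of blocks of $V^+\cap[v_0,m-u_i)$, and put
\[
\Xi_i=1+K_i+|E\cap[v_0+u_i,m)|.
\]
This sequence is nonincreasing and lies in $[1,2m+1]$. Hence there is $i_0\le M-\varrho^8$ such that $\Xi_i\ge\Xi/2$ for $i_0\le i<i_0+\varrho^8$, where $\Xi=\Xi_{i_0}$. From now on we only count triples with $v<m-u_{i_0}$ and $w\ge v_0+u_{i_0}$.

Remove from $V^+\cap[v_0,m-u_{i_0})$ every element that lies in more than $\varrho^3$ triples with $w\in E$, and call the result $V^\circ$. By (iii), at most $\Xi/\varrho^2$ elements are removed, and each element of $V^\circ$ lies in at most $2\varrho^3$ triples. Call a triple \emph{special} if $v$ is the left endpoint of a block of $V^\circ$, or if $\dist(w,E)\le\varrho^2$. There are at most $7\varrho^3\Xi$ special triples. Let $S_i$ count those with $u_i\le u\le u_{i+P}$. A triple is counted for at most $P+1$ values of $i$, so we may fix $i\in[i_0,i_0+\varrho^8)$ with
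\[
S_i\le28\,\Xi/\varrho^2 .
\]

\medskip\noindent\textbf{Step 2: Counting along runs.}
Let $B=V^\circ\cap[v_0,m-u_i)$. Let $v_1=\min B$, or $v_1=m-u_i$ if $B$ is empty, and let $G=(W-u_i)\cap[v_1,m-u_i)$.

If $v\in B\cap G$, then $[v+u_i,v+u_i+\varrho^2)$ meets $E$. Otherwise this interval would lie in $W\setminus E$, and by \eqref{eq:surplus} it would supply at least $t'\varrho^2>\varrho$ triples containing $v$, contrary to (iii). Thus $(u_i,v,v+u_i)$ is special, and $|B\cap G|\le S_i$.

List the elements of the disjoint sets $B$ and $G\setminus B$ in increasing order. Cut the list into groups, each made of a maximal run $B'\subseteq B$ followed by a maximal run $G'\subseteq G\setminus B$. A final run of $B$ may be left over. From its first element onward, $G$ has at most $S_i$ elements, so by (ii) this run has size at most $(S_i+c)/g$.

Consider one group. Put $v^*=\min B'$, $w^*=\min G'$ and $T=\max G'-v^*+1$. The point $v^*$ is the left endpoint of a block of $V^\circ$. Also, either $w^*-1\notin G$ or $w^*-1\in B\cap G$, and in both cases $\dist(w^*+u_i,E)\le\varrho^2$. The differences
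\[
w^*-v\quad(v\in B'),\qquad w-v^*\quad(w\in G')
\]
take $|B'|+|G'|-1$ distinct values $d\in[0,T)$. The number of all $d\in[0,T)$ with $u_i+d\notin U$ is $(1-t')T-(f(u_i+T)-f(u_i))$. Each of our differences with $u_i+d\in U$ gives a special triple containing $v^*$ or $w^*+u_i$, and there are at most $P$ of these. If $u_i+T>u_{i+P}$, then \eqref{eq:surplus} pays for them. If not, they are all counted by $S_i$. In either case $|B'|+|G'|$ is at most $(1-t')T+1$ plus the number of triples counted by $S_i$ that have $v\in B'$.

The groups occupy disjoint intervals, and there are at most $K_i+\Xi/\varrho^2$ of them. Since $(t-t')N\le C\Delta$, summation gives
\[
|B|+|G|\le(1-t)(m-u_i-v_1)+K_i+C(\Xi/\varrho^2+\Delta).
\]
We subtract (ii) at $w=v_1+u_i$. Because $1-t-g\ge1/\varrho$, we may then replace $v_1$ by $v_0$, and we obtain
\[
|B|\le(1-t-g)(N-u_i)-|E\cap[v_0+u_i,m)|/\varrho+K_i+C(\Xi/\varrho^2+\Delta).
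\]
Finally, every block of $V^+$ ends with two points outside $V$. Therefore
\begin{align*}
|V\cap[v_0,m-u_i)|&\le|B|+\Xi/\varrho^2-2(K_i-1)\\
&\le(1-t-g)(N-u_i)-\Xi_i/\varrho+C(\Xi/\varrho^2+\Delta).
\end{align*}
As $\Xi_i\ge\Xi/2$ and $\varrho$ is large, \eqref{eq:step} holds with $u=u_i$.
\end{proof}

\section{Proof of the projection bounds}

We now construct sets to which Lemma \ref{lem:sumset} applies. We may assume that $\delta=2^{-n}$ with $n$ large. After moving $\mu$ and $\lambda$ to the $\delta$-grid, we may also assume that they have finite support, provided that we bound balls of radius $8\delta$. Until Section \ref{sec:end}, all constants $C$ are absolute. Fix the parameters
\begin{gather*}
k=2\lceil\log n\rceil^2,\qquad \ell=k^2,\qquad L=k^4,\qquad R=L^3,\\
h=\lceil20\log k\rceil,\qquad \eps=2^{-h},\qquad H=20h+8,\qquad p=4^{-H}L^{-3}.
\end{gather*}
Note that $\eps\le\ell^{-10}$ and $1/p\le k^C$. An event holds \emph{with high probability} (whp) if it fails with probability at most $n^C2^{-k}$. We will freely intersect $n^C$ such events.

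Let $\omega_1,\omega_2$ be independent and uniform in $[0,1)$. Translate $\mu$ by $(\omega_1,0)$, keeping its name. Then choose $\theta\sim\lambda$ and $z=(x,b)\sim\mu$ independently, and put $y=\theta x+b+\omega_2$. Unless we say otherwise, every $\sigma$-algebra includes $\omega_1$ and $\omega_2$. Since $x$ and $y$ are uniform modulo $1$, whp
\begin{equation}\label{eq:grid}
\dist(x,2^{-j}\Z)>2^{-j-k}\quad\text{and}\quad\dist(y,2^{-j}\Z)>2^{-j-k}\qquad(0\le j\le3n).
\end{equation}

A dyadic interval has \emph{level} $j$ if its length is $2^{-j}$. We identify an interval $X$ of values of $x$, or an interval $I$ of values of $y$, with the corresponding strip in the plane, and we write $\mu(X\cap I)$ and so on. Let $I_j$ be the dyadic interval of level $j$ containing $y$, let $\F_j=\sigma(\theta,I_j)$, and put
\[
\Pi(j)=-\log\mu(I_j),\qquad D(j)=j-\Pi(j).
\]
Our aim is to bound $\Pi(j)-sj$ from below.

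\begin{definition}\label{def:tree}
Let $\nu$ be a finitely supported probability measure on an interval of length $1$. The \emph{tree} of $\nu$ has this interval as its root, and its nodes of level $j$ are disjoint intervals of length at most $2^{-j}$. Given such a node $J$ with $\nu(J)>0$, fix a median $c_J\in J$ of the conditional measure $\nu_J$, and let
\[
\alpha(J)=\nu_J\{x\mid |x-c_J|>2^{-j-2}\}.
\]
If $\alpha(J)\ge1/k$, the children of $J$ are its two halves. Otherwise they are the \emph{central} child $\{x\in J\mid|x-c_J|\le2^{-j-2}\}$ and the halves of the at most two remaining pieces of $J$.

Let $J_j$ be the node of level $j$ containing a given point. A \emph{branching set} of the point is obtained by including each $j$ independently with probability $\min\{1,k\alpha(J_j)\}$.
\end{definition}

We will often use the following property of medians. Suppose that a probability measure gives mass $\alpha$ to the points at distance more than $d$ from a median. Then two independent samples are more than $d$ apart with probability at least $\alpha/2$. Moreover, one sample is more than $d/2$ away from any prescribed point with probability at least $\alpha/2$.

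Let $U$ be a branching set of $\theta$ in the tree of $\lambda$. Let $\nu_m$ be the conditional law of $x$ given $\F_m$, and let $V_m$ be a branching set of $x$ in the tree of $\nu_m$, intersected with $[L,m)$.

The third set is built from counters. Roughly, the counter $r_w$ estimates the number of solutions of $u+v=w$, using only information about $y$ at scales much coarser than $2^{-w}$. Let $\alpha_u$ and $\theta_u$ be the $\alpha$-value and the left endpoint of the level $u$ node of $\theta$, with $\theta_u=0$ for $u<0$. Let $x_v=2^{-v}\lfloor2^vx\rfloor$, so that $x_{-1}=0$, and define the truncated projection
\[
y^{(j)}=b+\sum_{v\ge0}(x_v-x_{v-1})\theta_{j-v}.
\]
Then $|y^{(j)}-\pi_\theta z|\le(j+2)2^{-j}$. If $u+v\ge j$, then splitting the sum after its $v$th term shows that
\begin{equation}\label{eq:split}
y^{(j)}=\Phi(\theta,x_v)+\Psi(z)\quad\text{when $\theta$ ranges over a single node of level $u$.}
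\end{equation}

\begin{definition}\label{def:counters}
Let $\tau=(\tau_w)_{2L\le w\le2n}$ be independent uniform points of $[0,1)$. For fixed $\theta$ and $\tau$, let $\mathcal P_w$ be the partition of the points $z$ according to the dyadic interval of level $w-2L$ that contains $y^{(w-L)}+\tau_w$.

For $L\le v\le w$ and $\sigma\in\{0,1\}$, let $X_v^\sigma$ be the interval $[i2^{-v},(i+2)2^{-v})$ with $i\equiv\sigma\pmod2$ that contains $x$. It is \emph{proper} if it lies in a dyadic interval of level $v-L/2$. Consider the law of $x$ given $\theta$, $\tau$, $X_v^\sigma$ and the $\mathcal P_w$-cell of $z$, and fix a median of it. Let $\beta^\sigma_{w,v}$ be the mass at distance more than $2^{-v-4}$ from this median if $X_v^\sigma$ is proper, and $0$ otherwise. The \emph{counter} $r_w$ is a sum over $v$ and $\sigma$ of Bernoulli variables with means
\[
q^\sigma_{w,v}=p\,\alpha_{w-v}\,\beta^\sigma_{w,v},
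\]
all independent given $\theta,z,\tau$.

A scale $j\in[2L,2n-H]$ is \emph{smooth} if $r_w\ge R$ for some $w\in[j+6,j+H]$. Let $T$ be the set of the other scales in this range. A scale $w\ge\ell$ is \emph{concentrated} if some dyadic subinterval of $I_{w-\ell}$ of level $w+\ell$ has at least a $1-10^{-4}$ share of its mass. Finally, let
\[
W_m=(T+[8,H])\cap[3L,m),
\]
and let $E_m$ consist of the endpoints of the blocks of $W_m$, together with those $w\in W_m$ for which one of $w,w-1,w-2$ is not concentrated.
\end{definition}

Fix a real even function $\varphi$ with $\one_{[-1,1]}\le\widehat\varphi\le\one_{[-2,2]}$ and $|\varphi(y)|+|\varphi'(y)|\le C\exp(-|y|^{1/2}/C)$. Let $\varphi_j(y)=2^j\varphi(2^jy)$ and $\psi_j=\varphi_j-\varphi_{j-1}$. If $\phi$ is a function of the counters, let $\mu_\phi$ be the measure with density $\E[\phi\mid\theta,\tau,z]$ with respect to $\mu$.

Four lemmas describe these objects. The first is an uncertainty principle: the part of $\mu$ on which $j$ is smooth contributes almost nothing to $\pi_\theta\mu$ at frequency $2^j$. The second converts this into a statement about a single random point.

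\begin{lemma}\label{lem:fup}
Let $|\phi|\le1$ be a function of at most $L/2$ counters, all of index at most $j+L/2$, which vanishes unless $j$ is smooth. Then $\E\|\psi_j*\pi_\theta\mu_\phi\|_1\le2^{-L}$.
\end{lemma}

\begin{lemma}\label{lem:holes}
Whp, for all $0\le m'\le m\le n$,
\[
|W_m\cap[m',m)|\ge D(m)-D(m')+|E_m\cap[m',m)|/\ell^2-k^C .
\]
\end{lemma}

The other two lemmas limit the number of solutions of $u+v=w$ with a given $w$ and with a given $v$.

\begin{lemma}\label{lem:column}
Whp, whenever $2L\le w\le m\le n$ and $r_w<R$, there are at most $k^C$ elements $v\in V_m$ with $w-v\in U$.
\end{lemma}

\begin{lemma}\label{lem:row}
Whp, whenever $m\le n$ and $v\in V_m$, there are at most $k^C$ elements $u\in U$ for which $u+v$ is concentrated and $u+v\le m$.
\end{lemma}

We prove these lemmas after two elementary probabilistic facts, and then we deduce Theorem \ref{thm:main} and its corollaries.

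\subsection{Martingale and coding results}

\begin{lemma}\label{lem:mart}
Let $(\mathcal G_j)$ be a filtration and $1\le d\le n$. Let $\xi_j\in[0,1]$ be finitely many random variables such that $\xi_j$ is $\mathcal G_{j+d}$-measurable, and let $\bar\xi_j=\E[\xi_j\mid\mathcal G_j]$. Then whp
\[
\sum\xi_j\le2\sum\bar\xi_j+2dk\qquad\text{and}\qquad\sum\bar\xi_j\le2\sum\xi_j+2dk .
\]
\end{lemma}

\begin{proof}
Both $\exp(\xi_j-2\bar\xi_j)$ and $\exp(\bar\xi_j/2-\xi_j)$ have conditional expectation at most $1$. Multiply along each residue class modulo $d$, and apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:code}
In Definition \ref{def:tree}, choose the point according to $\nu$, and let $S$ be its branching set. Then whp $-\log\nu(J_j)\le|S\cap[0,j)|+k^2$ for all $j\le n$.
\end{lemma}

\begin{proof}
Give weight $1/2$ to each child of a halved node, $1-1/n$ to each central child, and $1/(4n)$ to every other child. Let $Q(J_j)$ be the product of the weights along the path to $J_j$. These products sum to at most $1$ over each level, so whp $\nu(J_j)\ge2^{-k}Q(J_j)$.

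Every level at which the node is halved belongs to $S$. Among the other levels below $j$, let $N_1$ be the number that lie in $S$, let $N_2$ be the number at which the path leaves the central child, and let $\Sigma$ be the sum of the $\alpha$-values. By Lemma \ref{lem:mart}, whp $N_2\le2\Sigma+2k$ and $k\Sigma\le2N_1+2k$. So these levels contribute at most $N_2\log(4n)+2\le N_1+k^2/2$ to $-\log Q(J_j)$.
\end{proof}

\subsection{Proofs of Lemmas \ref{lem:fup}--\ref{lem:row}}

\begin{proof}[Proof of Lemma \ref{lem:fup}]
Split $\phi$ according to the least $w\in[j+6,j+H]$ with $r_w\ge R$. It then suffices to prove the bound $2^{-2L}$ when $\phi$ vanishes unless $r_w\ge R$ and depends only on $(r_i)_{i\in S}$, where $w\in S$, $|S|\le L$ and $\max S\le w+L/2$. Fix $\omega_1$ and a frequency $\xi$ with $2^{w-H-1}\le|\xi|\le2^{w-5}$. Write $\ee(\cdot)=\exp(2\pi\sqrt{-1}\,\cdot)$.

\medskip\noindent\textbf{Step 1: A generating function.}
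For a partition $\mathcal X$ of $[0,2)$ into intervals and a function $f(\theta,\tau,z)$, define a seminorm by
\[
\|f\|_{\mathcal X}^2=\E_{\theta,\tau}\sum_{X\in\mathcal X}\sum_Z\frac{\big|\int_{Z\cap X}f\,d\mu\big|^2}{\mu(Z^*\cap X)} .
\]
Here $Z$ runs over the cells of the common refinement of the $\mathcal P_i$ with $i\in S$, and $Z^*$ is the cell of $\mathcal P_w$ containing $Z$. Terms with zero denominator are omitted. This seminorm is at most $\sup|f|$, and by Cauchy--Schwarz it increases when $\mathcal X$ is refined. We write $\|f\|_v$ when $\mathcal X$ is the dyadic partition of level $v$.

Divide the pairs $(v,\sigma)$ into $40L$ classes according to $\sigma$ and the residue of $v$ modulo $20L$. Take complex variables $\zeta_{i,v,\sigma}$ that depend only on $i$ when $i\ne w$, and only on the class of $(v,\sigma)$ when $i=w$. With the convention that $q^\sigma_{i,v}=0$ unless $L\le v\le i$, put
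\[
g_v=\prod_{i\in S}\prod_\sigma\big(1-q^\sigma_{i,v}+q^\sigma_{i,v}\zeta_{i,v,\sigma}\big),\qquad
f_v=\ee\big(\xi y^{(w+10L)}\big)\prod_{v'>v}g_{v'} .
\]
Suppose that the variable of one distinguished class has modulus at most $2$, and that all other variables have modulus at most $1$. We claim that
\begin{equation}\label{eq:contract}
\|f_0\|_0\le1 .
\end{equation}
For fixed $\theta$ and $\tau$, the function $g_v$ depends only on $Z$ and $x_v$. So $\|f_{v-1}\|_{v-1}\le\|f_v\|_v$ whenever $|g_v|\le1$. Also $\|f_v\|_v\le1$ for large $v$. It therefore suffices to show that
\begin{equation}\label{eq:local}
\|f_{v^-}\|_{v^-}\le\|f_{v^+}\|_{v^+},\qquad v^-=v-L/2,\quad v^+=v+10L,
\end{equation}
when $(v,\sigma)$ is in the distinguished class and $L\le v\le w$.

\medskip\noindent\textbf{Step 2: Cancellation.}
Refine the dyadic partition of level $v^-$ by the intervals $X^\sigma_v$. This can only increase the left side of \eqref{eq:local}. We compare the two sides separately on each resulting interval $X$ and each node $J\ni\theta$ of level $u=w-v$. Let $G=\prod_{v^-<v'\le v^+}g_{v'}$. If $X$ is part of an improper interval, then $|G|\le1$ and there is nothing to prove. So let $X$ be proper, and let $X'\supseteq X$ be dyadic of level $v^-$.

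For $i\in S$ we have $i-L\le u+v^-$. By \eqref{eq:split}, $y^{(i-L)}=\Phi_i(\theta)+\Psi_i(z)$ for $\theta\in J$ and $x\in X'$. Change variables to $\tau_i'=\tau_i+\Phi_i(\theta)\bmod1$. The vector $\tau'$ is uniform and independent of $\theta$, and we fix it. The restrictions of the partitions $\mathcal P_i$ to $X'$ are now independent of $\theta\in J$. For $v'>v^+$, the restriction of $g_{v'}$ to $X'$ is then also independent of $\theta$. Indeed, it involves only values $\alpha_{u'}$ with $u'<u$, and conditional laws on subintervals of $X'$.

Fix a cell $Z$, and let $Y$ run over the dyadic subintervals of $X$ of level $v^+$, with left endpoints $x_Y$. Applying \eqref{eq:split} to $y^{(w+10L)}$ gives
\[
\int_{Z\cap Y}f_{v^+}\,d\mu=c_Y\,\ee(\xi\Phi_Y(\theta)),\qquad \Phi_Y(\theta)=\theta x_Y+O(n2^{-w-10L}),
\]
where $c_Y$ does not depend on $\theta$. Let $G(\theta,Y)$ be the value of $G$ on $Z\cap Y$, or $1$ if this set is null. Let $\rho(Y)=\mu(Z^*\cap Y)/\mu(Z^*\cap X)$. The inequality we need holds if the kernel
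\[
\mathcal K(\theta,Y)=G(\theta,Y)\,\ee(\xi\Phi_Y(\theta))
\]
has operator norm at most $1$ from $L^2(\rho)$ to $L^2(\lambda_J)$.

The numbers $\alpha=\alpha_u$ and $\beta=\beta^\sigma_{w,v}$ are now constant, $|\mathcal K|\le1+p\alpha\beta$, and $G=1+O(pL^2)$. Take independent $\theta,\theta'\sim\lambda_J$ and $Y,Y'\sim\rho$. Comparing the operator norm with the Schatten $4$-norm,
\[
\|\mathcal K\|^4\le\E\,\mathrm{Re}\big[\mathcal K(\theta,Y)\overline{\mathcal K(\theta,Y')}\,\overline{\mathcal K(\theta',Y)}\mathcal K(\theta',Y')\big].
\]
The argument of this product is $2\pi\xi(\theta-\theta')(x_Y-x_{Y'})+o(2^{-H})$. With probability at least $\alpha\beta/4$ we have $|\theta-\theta'|\ge2^{-u-2}$ and $|x_Y-x_{Y'}|\ge2^{-v-5}$, and then $|\xi(\theta-\theta')(x_Y-x_{Y'})|$ lies in $[2^{-H-8},2^{-4}]$. Therefore
\[
\|\mathcal K\|^4\le(1+p\alpha\beta)^4\big(1-4^{-H}\alpha\beta/C\big)\le1 .
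\]
This proves \eqref{eq:local} and \eqref{eq:contract}.

\medskip\noindent\textbf{Step 3: Extracting coefficients.}
The function $f_0$ is a polynomial in the variables $\zeta$. By Hadamard's convexity theorem, the logarithm of the supremum of $\|f_0\|_0$ over a polydisc is convex in the logarithms of the radii. Averaging over the choice of the distinguished class, we see that \eqref{eq:contract} holds when all $40L$ variables with $i=w$ have modulus at most $2^{1/(40L)}$. Set them equal to a single variable $\zeta_w$. Then $\prod_vg_v=\E[\prod_{i\in S}\zeta_i^{r_i}\mid\theta,\tau,z]$. The vector $(r_i)_{i\in S}$ takes at most $(5n)^L$ values, so Cauchy's estimates give
\[
\big\|\ee(\xi y^{(w+10L)})\,\E[\phi\mid\theta,\tau,z]\big\|_0\le(5n)^L2^{-R/(40L)}\le2^{-20L}.
\]

A cell $Z^*$ of $\mathcal P_w$ projects under $\pi_\theta$ into an interval of length $2^{-w+2L+1}$. Over each subinterval of length $2^{-w+L}$, every $\mathcal P_i$ with $i\in S$ has at most two cells. So $Z^*$ contains at most $2^{3L}$ cells $Z$. By Cauchy--Schwarz, and after replacing $y^{(w+10L)}$ with $\pi_\theta z$,
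\[
\E\sum_{Z^*\in\mathcal P_w}\Big|\int_{Z^*}\ee(\xi\pi_\theta z)\,d\mu_\phi\Big|\le2^{-9L}.
\]
This holds for every $\xi$ in the support of $\widehat\psi_j$. For each $Z^*$, bound $\psi_j*\pi_\theta(\mu_\phi|_{Z^*})$ by Fourier inversion on the threefold dilate of the interval above, and by the decay of $\psi_j$ elsewhere. The expected total $L^1$ norm is at most $C2^{2L}2^{-9L}+C2^{2H-4L}\le2^{-2L}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:holes}]
Since $D(j+1)\le D(j)+1$, we may fix $3L\le m'<m$. All sums over scales below are restricted to $[m',m)$. Let $Z_j=\pm1$ indicate which half of $I_j$ contains $y$, let $M_j=\E[Z_j\mid\F_j]$, and let $\iota_j=\Pi(j+1)-\Pi(j)\ge0$. Then
\begin{equation}\label{eq:increment}
D(j+1)-D(j)=1-\iota_j=\log(1+M_jZ_j)\le\frac{M_jZ_j}{\ln2}-\frac{M_j^2}4 .
\end{equation}
We will bound all fluctuations in terms of
\[
\A=\sum_{|i-j|\le2\ell}\min\{1,\iota_i\}\,M_j^2,
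\]
and then absorb $\A$ into the negative terms in \eqref{eq:increment}.

Let $F$ be the union of those blocks of $\{j\in\Z\mid\dist(j,T)>h\}$ that contain a point at distance more than $10h$ from $T$. Let $N$ be the number of these blocks that meet $[m',m)$. Call $j$ \emph{far} if $\dist(j,T)>\ell$. The points of $F\cap[m',m)$ that are not far form at most $2N$ intervals, each of length at most $2\ell$. We call these the \emph{middle intervals}. Given $\phi$, we write $\nu$ for the translate of $\pi_\theta\mu_\phi$ by $\omega_2$.

\medskip\noindent\textbf{Step 1: Far scales.}
Let $\phi$ be the indicator that $j$, and at most $2k$ prescribed smaller scales, are all far. If $|c|\le1$ is $\F_j$-measurable, then
\begin{equation}\label{eq:flat}
|\E[\phi\,cZ_j]|\le C2^{-\ell/2}.
\end{equation}
To see this, regard $g=cZ_j$ as a function of $y$, so that the left side is $|\E\int g\,d\nu|$. Outside an event of probability $O(2^{-\ell/2})$, the point $y$ is more than $2^{-j-\ell/2}$ away from $2^{-j-1}\Z$. So we may replace $\nu$ by $\varphi_{j+\ell}*\nu$, with error $O(2^{-\ell/2})$. By Lemma \ref{lem:fup} we may then replace it by $\varphi_{j-\ell}*\nu$. Since $g$ has mean zero on each dyadic interval of level $j$, the remaining integral is at most $2^{-j}\|\varphi_{j-\ell}'\|_1\le C2^{-\ell}$.

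Let $\chi_j=\min\{1,\iota_j\}M_j^2$. Given $\F_j$, this is a function of $Z_j$ with values in $[0,M_j^2]$, and it equals $M_j^2$ for at least one sign. Fix $1\le A\le n^3$, and define
\[
S_j=\sum_{i<j,\ i\text{ far}}M_iZ_i,\qquad Y_j=S_j^2+100k\Big(A+k^2-\sum_{i<j}\chi_i\Big).
\]
We stop both sequences as soon as $\sum_{i<j}\chi_i>A$, so that $Y_j\ge S_j^2+k^3$. If $j$ is not far, then $Y_{j+1}\le Y_j$. Suppose that $j$ is far and that we have not stopped. Put $\eta=k^2M_j^2/Y_j\le1/k$ and $\xi=k(Y_{j+1}-Y_j)/Y_j$. Then $\xi^2\le9\eta$, and the average of $\xi$ over the two signs of $Z_j$ is at most $-49\eta$. Since $(1+\xi/k)^k\le1+\xi+\xi^2$, it follows that in all cases
\[
Y_{j+1}^k\le Y_j^k+\one_{j\text{ far}}\,Q_jZ_j .
\]
Here $Q_j$ is a polynomial of degree at most $2k$ in the indicators $\one_{i\text{ far}}$ with $i<j$, whose coefficients are $\F_j$-measurable and bounded by $n^{Ck}$. By \eqref{eq:flat}, $\E Y_m^k\le(100k(A+k^2))^k+1$. So whp $S_m^2\le200k(A+k^2)$. Letting $A$ range over powers of $2$ and using $\sum\chi_j\le\A$, we conclude that whp
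\begin{equation}\label{eq:far}
\sum_{j\text{ far}}M_jZ_j\le C\sqrt{k(\A+k^2)}\le\eps\A+k^C .
\end{equation}

\medskip\noindent\textbf{Step 2: Middle intervals.}
Let $[i,j)\subseteq[m',m)$ with $4h\le j-i\le2\ell$. Let $\B$ be the event that $D(j)-D(i)\ge4h$ and that $I_{i+h}$ is neither the first nor the last interval of its level in $I_i$. For fixed $\theta$, this is a union of dyadic intervals of level $j$. Let $q=\mathbb P(\B\mid\F_i)$. Call $[i,j)$ \emph{bad} if $\B$ occurs and all scales in $[i,j]$ are smooth.

Let $0\le\phi\le1$ be a function of at most $L/2$ counters of index at most $i+L/2$, which vanishes unless all scales in $[i,j]$ are smooth. We claim that for every $\F_i$-measurable $0\le c\le1$,
\begin{equation}\label{eq:bad}
\E[\phi\,c\,\one_\B]\le\eps\,\E[\phi\,c\,q\one_{\B^c}]+2^{-\ell}.
\end{equation}
Let $\vartheta(y)=C\varphi(y/C)^2$, with $C$ so large that $\vartheta\ge\one_{[-1,1]}$ and $\widehat\vartheta$ is supported in $[-1,1]$. For a dyadic interval $I$ of level $i$, let $g_I(y)=\sum\vartheta(2^j(y-y'))$, where $y'$ runs over the centers of the level $j$ intervals in $\B\cap I$. Then $\sum_Ig_I\le C$ and
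\[
\nu(\B\cap I)\le\int g_I\,d\nu=\int g_I\,(\varphi_j*\nu).
\]
By Lemma \ref{lem:fup}, replacing $\varphi_j$ by $\varphi_{i+2h}$ produces errors whose sum over $I$ has expectation $O(\ell2^{-L})$. The points $y'$ are at distance at least $2^{-i-h}$ from the complement of $I$, so the decay of $\varphi$ gives $\sum_I\one_{I^c}|g_I*\varphi_{i+2h}|\le2^{-L}$. On $I$ itself, $|g_I*\varphi_{i+2h}|\le C2^{i+2h}|\B\cap I|$. By the definition of $\B$, its Lebesgue measure satisfies $|\B\cap I|\le2^{-i-4h}q$. So, apart from these errors, $\nu(\B\cap I)\le\frac12\eps q\,\nu(I)$, and hence $\nu(\B\cap I)\le\eps q\,\nu(I\setminus\B)$. This proves \eqref{eq:bad}.

Fix $j-i$ and the residue of $i$ modulo $2\ell$. This gives a family of disjoint intervals, which we index by $i$. Let $\Gamma=\sum_iq_i\one_{\B_i^c}$, and let $\Gamma_i$ be the part of this sum with index less than $i$. For $1\le A\le n^3$, let $b_i$ be the indicator that the interval at $i$ is bad and $\Gamma_i\le A$. Let $e_r$ be the $r$th elementary symmetric polynomial in the $b_i$. Applying \eqref{eq:bad} to the last factor of each monomial, we get
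\[
\E e_r\le\eps(A+1)\,\E e_{r-1}+n^r2^{-\ell}\qquad(1\le r\le k).
\]
Thus $\E e_k\le(\eps(A+1)+1)^k$. Since $e_k=\binom{\sum b_i}{k}$, whp $\sum b_i\le2k(\eps(A+1)+1)$. Letting $A$ range over powers of $2$, we find that whp the family has at most $Ck(\eps\Gamma+1)$ bad intervals.

Next we bound $\Gamma$. On $\B$, some $j'\in[i,j)$ has $|M_{j'}|\ge1/(4\ell)$, and $\Pi(j)-\Pi(i)\ge-\log q\ge1-q$. So on $\B$, the terms of $\A$ with both indices in $[i,j)$ sum to at least $(1-q)/(16\ell^2)$. Hence $\sum_i(1-q_i)\one_{\B_i}\le16\ell^2\A$. The variables $(1-q_i)\one_{\B_i}$ and $q_i\one_{\B_i^c}$ have the same conditional mean, so Lemma \ref{lem:mart} gives $\Gamma\le C(\ell^2\A+k)$ whp. There are at most $4\ell^2$ families. Therefore whp the bad intervals have total length at most $C\eps\ell^6\A+k^C$.

The set $T$ does not depend on $\omega_2$. Given $\omega_1,\theta,z$ and $T$, but not $\omega_2$, the binary digits of $y$ are independent and fair. By Lemma \ref{lem:mart}, whp there are at most $8\eps N+2hk$ middle intervals $[i,j)$ for which $I_{i+h}$ is first or last in $I_i$. Any other middle interval is either bad or satisfies $D(j)-D(i)<4h$. So whp the total increase of $D$ over the middle intervals is at most
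\begin{equation}\label{eq:middle}
9hN+C\eps\ell^6\A+k^C .
\end{equation}

\medskip\noindent\textbf{Step 3: Summation.}
Let $T'=T+[-10h,10h]$, so that $T+[8,H]=T'+10h+8$. The set $T'$ contains the complement of $F$, and $18h$ points of each finite block of $F$. Hence
\[
|[m',m)\setminus F|\le|W_m\cap[m',m)|-18hN+CH .
\]
Together with \eqref{eq:increment}, \eqref{eq:far} and \eqref{eq:middle}, this gives
\[
D(m)-D(m')\le|W_m\cap[m',m)|-9hN-\sum_{j\notin F}\iota_j-\frac14\sum_{j\text{ far}}M_j^2+C\eps\ell^6\A+k^C .
\]
In each term of $\A$, either $i\notin F$, or $j$ is far, or $i\in F$ and $\dist(i,T)\le3\ell$. Thus
\[
\A\le C\ell\sum_{j\notin F}\iota_j+C\ell\sum_{j\text{ far}}M_j^2+C\ell^2N .
\]
Since $\eps\le\ell^{-10}$, we obtain
\[
D(m)-D(m')\le|W_m\cap[m',m)|-N-\frac12\sum_{j\notin F}\iota_j+k^C .
\]
Finally, all but $C\ell(N+1)$ of the points $w\in E_m\cap[m',m)$ satisfy $[w-2\ell,w+2\ell]\subseteq[m',m)\setminus F$. Such a $w$ is not an endpoint of a block of $W_m$. So one of $w,w-1,w-2$ is not concentrated, which forces $\sum_{|j-w|\le2\ell}\iota_j\ge10^{-4}$. Therefore $|E_m\cap[m',m)|\le C\ell(N+1+\sum_{j\notin F}\iota_j)$, and the lemma follows.
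\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:column}]
Fix $w$ and $m$. All sums are over $L\le v\le w$. In this proof, $X\preceq Y$ means that whp $X\le k^C(Y+1)$. Let $\gamma_v$ be the $\alpha$-value of the level $v$ node of $x$ in the tree of $\nu_m$. Applying Lemma \ref{lem:mart} to the independent choices that define $U$, $V_m$ and $r_w$, we get
\[
|\{v\in V_m\mid w-v\in U\}|\preceq\sum_v\alpha_{w-v}\gamma_v,\qquad\sum_{v,\sigma}\alpha_{w-v}\beta^\sigma_{w,v}\preceq r_w .
\]
It remains to compare the two sums.

For a cell $Z$ of $\mathcal P_w$, let $N^\sigma_v(Z)$ be the union of the dyadic intervals of level $v+5$ that contain a point $x'$ at distance more than $2^{-v-3}$ from the median attached to $Z$ and $X^\sigma_v(x')$. For null sets we choose the median arbitrarily. Let $N_v(Z)=N_v^0(Z)\cup N_v^1(Z)$.

First let $Z$ be the cell of $z$. Condition on $\theta,\tau,Z,x_{v-L/2}$ and $X_v^\sigma$. The event that $X^\sigma_v$ is proper and $x\in N_v^\sigma(Z)$ then has probability at most $\beta^\sigma_{w,v}$. For fixed $\sigma$ and for $v$ in a fixed residue class modulo $L$, these conditionings form a filtration, and each event is determined at the next stage. By \eqref{eq:grid}, all the $X^\sigma_v$ are proper. So Lemma \ref{lem:mart} gives
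\[
\sum_v\alpha_{w-v}\one_{x\in N_v(Z)}\preceq\sum_{v,\sigma}\alpha_{w-v}\beta_{w,v}^\sigma .
\]

Now condition on $\F_m$ and $\tau$, so that $x$ has law $\nu_m$. The strip $I_m$ meets at most two cells of $\mathcal P_w$. Fix one of them, $Z$. A node $J$ of level $v$ lies in a single interval of the form $X_v^\sigma$. If two points of $J$ are more than $2^{-v-2}$ apart, then one of them is in $N_v(Z)$. Hence $\alpha(J)\le4\nu_m(N_v(Z)\mid J)$. Apply Lemma \ref{lem:mart}, in the filtration of the tree, to the events that the level $v+2k$ node of $x$ meets $N_v(Z)$. By \eqref{eq:grid}, such an event implies that $x\in N_v(Z)$. Therefore
\[
\sum_v\alpha_{w-v}\gamma_v\preceq\sum_v\alpha_{w-v}\one_{x\in N_v(Z)}
\]
for both choices of $Z$, and in particular for the cell of $z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:row}]
Fix $L\le v<m$. We write $w=u+v$, and we may restrict attention to $v\le w\le m-\ell$. Let $X$ be the dyadic interval of level $v+5$ containing $x$. A \emph{neighbor} of $X$ is a translate $X'=X+i2^{-v-5}$ with $4\le|i|\le32$. The statements below hold whp for all neighbors at once.

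\medskip\noindent\textbf{Step 1: A neighbor survives in the fiber.}
Let $J$ be the level $v$ node of $x$ in the tree of $\nu_m$. A node of level $j<v$ with more than one child is longer than $X$, so at most two such nodes of each level meet $X$. Hence at most $8n+1$ nodes of level $v$ meet $X$, and whp $\nu_m(J)\ge2^{-k}\nu_m(X)$. Also, whp $v\in V_m$ implies $\alpha(J)\ge2^{-k}$. In that case a share of at least $2^{-k-1}$ of $\nu_m(J)$ is more than $2^{-v-3}$ away from $x$. So whp, if $v\in V_m$, then some neighbor $X'$ satisfies
\begin{equation}\label{eq:neighbor}
\rho_m\ge2^{-3k},\qquad\text{where }\rho_j=\mu(X'\cap I_j)/\mu(X\cap I_j).
\end{equation}
We work with this neighbor.

For $d\in\{\ell/4,\ell\}$ and $Y\in\{X,X'\}$, let $P_Y(I)=\mu(Y\cap I)/\mu(Y\cap I_{w-d})$, where $I$ runs over the dyadic subintervals of $I_{w-d}$ of level $w+d$. Let $\kappa_d(w)=\sum_I\sqrt{P_X(I)P_{X'}(I)}$. Given $X$, the sequence $\sqrt{\rho_j}$ is a supermartingale, $\E\sqrt{\rho_0}\le1$, and
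\[
\E[\sqrt{\rho_{w+d}}\mid\F_{w-d},X]=\kappa_d(w)\sqrt{\rho_{w-d}} .
\]
By Markov's inequality, whp the product of the $\kappa_d(w)$ along each residue class modulo $2d$ is at least $2^{-k}\sqrt{\rho_m}$. So \eqref{eq:neighbor} implies that
\begin{equation}\label{eq:kappa}
\kappa_{\ell/4}(w)\ge0.999\quad\text{and}\quad\kappa_\ell(w)\ge0.999\quad\text{for all but $k^C$ scales $w$.}
\end{equation}

\medskip\noindent\textbf{Step 2: Aligned directions are rare.}
Fix $z$ and $X'$. For $Y\in\{X,X'\}$ and a direction $\theta^*$, define the \emph{inner} and \emph{outer} parts of $Y$ by the conditions
\[
|\pi_{\theta^*}(z'-z)|\le2^{-w-20}\qquad\text{and}\qquad|\pi_{\theta^*}(z'-z)|\le2^{-w+\ell/2}
\]
on $z'\in Y$. Let $\Theta_u$ be the set of $\theta^*$ in the support of $\lambda$ such that, for both choices of $Y$, the outer part has positive mass and the inner part has at least $0.9$ times this mass.

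Suppose that the level $u$ node of $\theta$ meets $\Theta_u$, and let $\theta^*$ be the least point of the intersection. If $|\theta-\theta^*|\ge2^{-u-4}$, then $\pi_\theta$ maps the two inner parts to sets that are at least $2^{-w-10}$ apart and lie within $2^{2-w}$ of $\pi_\theta z$. By \eqref{eq:grid}, both inner parts lie in the strip $I_{w-\ell/4}$. Moreover, $Y\cap I_{w-\ell/4}$ lies in the outer part of $Y$. Hence $\kappa_{\ell/4}(w)\le2\sqrt{0.1}$, and by \eqref{eq:kappa} this happens for at most $k^C$ values of $u$.

Now we use the independence of $\theta$ and $z$. Given $z$ and the level $u$ node, the level $u+4$ node of $\theta$ contains a point more than $2^{-u-3}$ away from $\theta^*$ with probability at least $\alpha_u/2$. When it does, $|\theta-\theta^*|\ge2^{-u-4}$. So Lemma \ref{lem:mart}, in the filtration of the tree of $\lambda$, gives
\begin{equation}\label{eq:aligned}
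\sum_u\alpha_u\one_{\theta\in\Theta_u}\le k^C .
\end{equation}

\medskip\noindent\textbf{Step 3: Concentrated scales are mostly aligned.}
Give the scale $w$ the weight $\alpha_{w-v}$, and let $\Sigma$ be the total weight of the concentrated scales. For concentrated $w$, let $I^*$ be the heavy subinterval of $I_{w-\ell}$. By Lemma \ref{lem:mart} for $(\F_j)$, the concentrated scales with $y\notin I^*$ have weight $\Sigma'\le2\cdot10^{-4}\Sigma+k^C$. By the same lemma for the filtration enlarged by $X$, those with $P_X(I^*)<0.99$ (for $d=\ell$) have weight at most $200\Sigma'+k^C$.

At any other concentrated scale with $\kappa_\ell(w)\ge0.999$, the total variation distance between $P_X$ and $P_{X'}$ is at most $\sqrt{1-\kappa_\ell(w)^2}<0.05$. So $P_{X'}(I^*)\ge0.9$, and \eqref{eq:grid} shows that $\theta\in\Theta_u$. By \eqref{eq:kappa} and \eqref{eq:aligned}, $\Sigma\le\Sigma/2+k^C$. Finally, Lemma \ref{lem:mart} for the choices that define $U$ shows that whp at most $2k\Sigma+2k$ of the concentrated scales have $w-v\in U$.
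\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:end}
Constants may now depend on $a$ and $t$, locally uniformly. Assume that \eqref{eq:grid} and the conclusions of Lemmas \ref{lem:holes}--\ref{lem:row} hold, and that Lemma \ref{lem:code} holds for $\lambda$ and for every $\nu_m$. The event that we discard has probability at most $n^C2^{-k}\le n^{-100}$.

Choose $m\in[0,n]$ that minimizes $\Pi(m)-sm$, and put $g=1-s$. Then
\[
D(m)-D(w)\ge g(m-w)\qquad(0\le w\le m).
\]
The numbers $t$, $g$ and $1-t-g=s-t$ are positive. We may assume that $m\ge2$, since otherwise \eqref{eq:final} below is trivial. We check the hypotheses of Lemma \ref{lem:sumset} for $U\cap[0,m)$, $V_m$, $W_m$ and $E_m$, with $\varrho=k^C$ and $c=\log K+k^C$ for a large absolute exponent $C$.

Hypothesis (i) follows from Lemma \ref{lem:code}, because a node of level $u\le n$ has $\lambda$-measure at most $K2^{-tu}$. Hypothesis (ii) follows from Lemma \ref{lem:holes}. If $w\in W_m$, then $r_w$, $r_{w-1}$ and $r_{w-2}$ are all less than $R$. If moreover $w\notin E_m$, then $w$, $w-1$ and $w-2$ are all concentrated. So (iii) follows from Lemmas \ref{lem:column} and \ref{lem:row}. Consequently
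\[
|V_m|\le(s-t)m+C\Delta\log(2+n/\Delta),\qquad\text{where }\Delta=\log K+k^{C_1}
\]
and $C_1$ is absolute.

Let $J_m$ be the level $m$ node of $x$ in the tree of $\nu_m$. The strips $J_m$ and $I_m$ intersect in a set of diameter at most $4\cdot2^{-m}$, so $\mu(I_m)\nu_m(J_m)\le16K2^{-am}$. By Lemma \ref{lem:code},
\[
\Pi(m)+|V_m|\ge am-\log K-L-k^2-4 .
\]
Since $a-(s-t)=s$, the last two displays and the choice of $m$ give
\begin{equation}\label{eq:final}
\Pi(j)\ge sj-C\Delta\log(2+n/\Delta)\qquad(0\le j\le n).
\end{equation}
By \eqref{eq:grid}, $B(y,8\delta)\subseteq I_{n-k-3}$. Hence $\pi_\theta\mu(B(\pi_\theta z,8\delta))\le(2K)^{(\log n)^{C_0}}\delta^s$ for an absolute constant $C_0$, once $n$ is large. This inequality is not affected by the translations $\omega_1,\omega_2$, and it involves none of the other auxiliary choices. The theorem follows.\qed

\subsection{Proofs of Corollaries \ref{cor:sets} and \ref{cor:gauge}}
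For Corollary \ref{cor:sets}, apply Theorem \ref{thm:main} to the uniform measures on $P$ and $\Theta$. By Markov's inequality, for $99\%$ of the $\theta$ its conclusion fails for at most $|P|/200$ points. So $P'$ contains at least $|P|/200$ points for which it holds. For small $\delta$, an interval of length $\delta$ contains the projections of at most $\Lambda(\delta)\delta^s|P|/200$ of these points.

For Corollary \ref{cor:gauge}, put $t=2s-a$. After rescaling and applying symmetries, it suffices to treat the maps $\pi_\theta$ and a set $A\subseteq[0,1)^2$. We use Frostman's lemma for general gauges \cite{Carleson}: an analytic set of positive Hausdorff measure for a gauge $f$ carries a probability measure that gives mass $O(f(r))$ to every ball of radius $r$. Let $\mu$ be such a measure on $A$ for $f(r)=r^a$. Let $(f_1,f_2)=(r^s\Lambda(r),r^t)$ in case (a), and $(f_1,f_2)=(r^s,r^t/\Lambda(r))$ in case (b). Define the Borel set
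\[
\Theta=\Big\{\theta\ \Big|\ \sum_n\mu\{z\mid\pi_\theta\mu(B(\pi_\theta z,2^{-n}))>f_1(2^{-n})/n\}=\infty\Big\}.
\]
If $\theta\notin\Theta$, then the Borel--Cantelli lemma and the mass distribution principle show that $\pi_\theta A$ has infinite measure for the gauge $f_1$.

Suppose that $\Theta$ has positive measure for the gauge $f_2$, and let $\lambda$ be a corresponding Frostman measure on it. In case (a), apply Theorem \ref{thm:main} with $\delta=2^{-n}$. In case (b), apply it with $t$ replaced by $t_n=t+(\log n)^{C_0+1}/n$. This is allowed because $(\log u)^{C_0+1}/u$ is eventually decreasing, so that $\lambda$ is a $(2^{-n},t_n,K)$-measure with $K$ independent of $n$. It improves the bound by a factor $\Lambda(\delta)^{1/2}$. In both cases, the $n$th term of the series defining $\Theta$ has $\lambda$-integral at most $n^{-100}$ for large $n$. Hence the series converges $\lambda$-almost everywhere, which contradicts $\lambda(\Theta)=1$.\qed

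\end{document}
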